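# The $p$-adic arithmetic Gan–Gross–Prasad formula with ramification

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F/F_0$ be a CM extension with $F_0\ne\mathbf Q$. Let $V=(V_n,V_{n+1}=V_n\oplus Fu)$ be a totally definite incoherent pair of hermitian spaces, with $(u,u)=1$ (this is no loss of generality). Put $\mathrm H=\mathrm U(V_n)\subset \mathrm G=\mathrm U(V_n)\times\mathrm U(V_{n+1})$.

Let $L/\mathbf Q_p$ be finite, with ring of integers $O$. Let $\pi$ be a distinguished, stable, ordinary cuspidal representation of $\mathrm G(\mathbf A)$ over $L$, trivial at infinity, with base change $\Pi$. Disegni and Zhang [DZ, §1.3] conjectured that, for non-exceptional $\Pi$,
$$h_\pi\big(Z_\pi(\phi),Z_{\pi^\vee}(\phi')\big)=e_p(\mathrm M_\Pi)^{-1}\cdot\tfrac14\,\partial\mathscr L_p(\mathrm M_\Pi)\cdot\alpha(\phi,\phi')\qquad(\phi\in\pi,\ \phi'\in\pi^\vee).\tag{1}$$
The left side is the $p$-adic height of Gan–Gross–Prasad cycles, and $\mathscr L_p$ is the cyclotomic $p$-adic $L$-function.

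I take all notation and normalizations, including signs, from [DZ]. As there, I use the endoscopic classification [Mok, KMSW] and assume Hypothesis 11.1.2 of [DZ] on the cohomology of unitary Shimura varieties. That hypothesis already enters the formulation of (1).

### Previous results

For $n=1$, (1) is essentially the $p$-adic Gross–Zagier formula [PR, Dis]. For $n\ge2$, the best result I know is the main theorem of [DZ]. It proves (1) under the following conditions.

1. $F/F_0$ is unramified at all finite places.
2. All places above $2$ split in $F$.
3. $p>2n$.
4. At every split place $v$, one of $\pi_{n,v},\pi_{n+1,v}$ is unramified.
5. Every $v\mid p$ splits in $F$, and $\pi_v$ is unramified.
6. At every inert place, $\pi_v$ is *mild*.

Here *mild* means one of the following:

- $\epsilon(V_v)=1$ and both factors are unramified;
- $\epsilon(V_v)=(-1)^n$, $\pi_{n,v}$ is unramified, and $\pi_{n+1,v}$ is almost unramified but not unramified;
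- $\epsilon(V_v)=-1$ and both factors are almost unramified but not unramified.

### New results

At a nonsplit finite place $v$, call $\pi_v$ *principal* if $\mathrm G_v$ is quasi-split and $\pi_v$ is a constituent of a unitary principal series. The inducing character may be arbitrarily ramified. The place $v$ may be dyadic or ramified in $F$.

**Theorem A.** *Assume condition 5. Assume that each prime $\ell\neq p$ satisfies one of the following.*

- **(A)** *$\pi_v$ is principal at every nonsplit $v\mid\ell$.*
- **(B)** *$\ell$ is odd, and every nonsplit $v\mid \ell$ is inert with $\pi_v$ mild.*

*Then (1) holds.*

Thus conditions 1–4 are removed and condition 6 is weakened. The theorem of [DZ] is a special case.

**Corollary B.** *Under these hypotheses, $\operatorname{ord}_{\chi=\mathbf 1}\mathscr L_p(\mathrm M_\Pi)=1$ implies $Z_\pi\ne0$, and so $\dim_L H^1_f(F,\rho_\Pi)\ge1$. The dimension equals $1$ if $p$ is also admissible in the sense of [LTXZZ].*

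*The hypotheses hold whenever condition 5 holds and $\Pi$ is unramified at the nonsplit finite places.*

If $\Pi$ is unramified at the nonsplit finite places, its root number is $-1$ exactly when $[F_0:\mathbf Q]$ is odd and $n\equiv1,2\pmod 4$. Condition 1 forces $[F_0:\mathbf Q]$ to be even, so [DZ] covers none of these cases.

Condition 3 is removed by the next theorem. Disegni and Liu proved it for $p>2n$ [DL, Theorem A.8].

**Theorem C.** *Let $p$ be any prime and $E/\mathbf Q_p$ finite. Let $\mathcal X/O_E$ be smooth and projective of pure relative dimension $2n-1$. Let $z_1,z_2$ be homologically trivial codimension-$n$ cycles on the generic fibre whose closures are disjoint. Then their $p$-adic biextension is crystalline.*

I do not prove the whole conjecture. Condition 5 remains, and at nonsplit places general supercuspidal representations, for example, are not treated.

### Method

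I use the comparison of relative trace formulas of [DZ], and show that each new bad place contributes zero to both sides. No integral model or arithmetic transfer identity is needed at these places.

- At split places I use universal norms, an idea going back to Perrin-Riou [PR].
- At principal places I use $U$-operators to separate the two cycles under the Hodge–Tate period map. A congruence relation, deduced from the existence of Igusa stacks, then shows that the first cycle bounds away from the second.

## 2. Results quoted from [DZ]

Assume condition 5. We may enlarge $L$ freely.

Let $K=\prod K_v$ be a neat level with $K_p$ hyperspecial. The Shimura variety $X_K/F$ is smooth and projective of dimension $2n-1$. Let $f_1,f_2$ be right-$K^p$-invariant Hecke measures away from $p$, standard at infinity, and put $f=f_1\star f_2^\vee$. Section 11.2 of [DZ] defines codimension-$n$ cycles
$$z_{i,N}=Z^{\dagger,N}_{K_p}.T(f_i)\quad\text{on }X_K .$$
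They are combinations of Hecke translates of the diagonal cycle $Z$, with denominators bounded independently of $N$.

Suppose that:

- at some split place $v_*\nmid p$, the measure $f_{1,v_*}$ is bi-$K_{v_*}$-invariant with regular semisimple support, and $f_{2,v_*}=e_{K_{v_*}}$;
- each $T(f_i)$ sends cohomology into its tempered ordinary part;
- $f'$ is a quasicuspidal Gaussian that purely matches $f$ and has regular semisimple support at $v_*$.

Then the translates occurring in $z_{1,N}$ are disjoint from those occurring in $z_{2,N}$ (Lemma 11.4.5). Put $\mathscr J_{v,N}=\sum_{w\mid v}h_w(z_{1,N},z_{2,N})$.

An *auxiliary operator* is a spherical Hecke measure at finitely many split places. These places can be chosen outside any given finite set. I omit the root of unity $\kappa(\mathbf 1_\infty)^{-1}$ by which [DZ] rescales the analytic distribution. All numbers below refer to [DZ].

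**(D1)** (§11.4, Proposition 7.3.1.) The arithmetic and analytic distributions satisfy
$$\mathscr J(f)=\lim_N\sum_{v\nmid\infty}\mathscr J_{v,N},\qquad \partial\mathscr I(f')=\lim_N\sum_{v\nmid\infty\text{ nonsplit}}\mathscr D_{v,N}.$$
Here $\mathscr D_{v,N}$ is a finite linear combination of derivatives of orbital integrals $\partial\mathscr I_{\gamma,v}(f'_v)$. The orbits $\gamma$ that occur are regular semisimple and match the nearby pair $V(v)_v\not\cong V_v$.

**(D2)** (§§3.5–3.6, Propositions 9.4.2 and 11.5.1, Theorem 12.1.1.) Let $v$ be nonsplit, above a prime satisfying (B). There are subgroups $K_v,K'_v$, hyperspecial for almost all $v$, such that $e_{K'_v}$ purely matches $e_{K_v}$ and $J_{\pi_v}(e_{K_v})\neq0$.

If $f_{i,v}=e_{K_v}$ and $f'_v=e_{K'_v}$, then $\mathscr J_{v,N}=\mathscr D_{v,N}$. When $K_v$ is not hyperspecial, one must first multiply the $f_i$ by suitable auxiliary operators, which preserve the non-vanishing of the relative character. The level may be arbitrary at split places and at places of other residue characteristics.

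This input contains the arithmetic fundamental lemma and the known arithmetic transfer identities.

**(D3)** (Proposition 11.4.6.) $\mathscr J_{v,N}=0$ for all split $v$ outside a finite set independent of $N$.

**(D4)** (Proposition 11.4.7.) For $v\mid p$, $\lim_N\mathscr J_{v,N}=0$. The proof uses $p>2n$ only through Proposition 10.3.2, which Theorem C replaces.

**(D5)** (Lemma 11.2.3 and its proof.) Fix $\mathfrak p\mid p$ and put $r=N!$. Let $F_r/F$ be the abelian extension with group
$$\Gamma_r=\mathrm U(1)(F_0)\backslash \mathrm U(1)(\mathbf A^\infty)/K(\mathfrak p^r),$$
the level being maximal away from $\mathfrak p$. Then $z_{2,N}=\mathrm N_{F_r/F}(C_r.T(f_2))$. The cycle $C_r$ is defined over $F_r$, has denominators bounded independently of $N$, and is supported on the translates that make up $Z^{\dagger,N}_{K_p}$.

**(D6)** (Proposition 4.3.2, Lemma 4.6.2, §12.3.) Suppose matching components are given at the finite places, as above at $v_*$, with $\prod_vJ_{\pi_v}(f_v)\ne0$. One can choose the Gaussian and insert auxiliary operators so that:

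- the other two conditions above hold;
- the relative character remains nonzero;
- only $\pi$ and $\Pi$ contribute to the spectral expansions.

If $\mathscr J(f)=\partial\mathscr I(f')$ for one such choice, then (1) holds.

Section 12 of [DZ] has conditions 1–3 as standing assumptions, but the two statements quoted from it do not use them. Theorem 12.1.1 is local. The reduction in §12.3 uses only multiplicity one, a computation at $p$, and spectral matching. By the product formula, the product of the spectral transfer factors of §3.5 depends only on $n$, so it is unchanged when $F/F_0$ ramifies.

## 3. Linking numbers and split places

Let $E/\mathbf Q_\ell$ be finite with $\ell\ne p$, and let $X/E$ be smooth and projective of pure dimension $2n-1$. Call a codimension-$n$ cycle *null* if its class in the absolute cohomology $H^{2n}(X,L(n))$ vanishes.

Let $z_1,z_2$ be null with disjoint supports. Choose a *primitive* of $z_1$, meaning a class $\eta\in H^{2n-1}(X-|z_1|,L(n))$ with boundary $\mathrm{cl}(z_1)$. Beilinson's linking number [Bei] is
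$$\langle z_1,z_2\rangle=\operatorname{Tr}\big(\eta\cup \mathrm{cl}(z_2)\big)\in H^1(E,L(1))=L .$$
It is independent of $\eta$ because $z_2$ is null. By [DL, Proposition A.7], the local $p$-adic height is a fixed multiple of it.

The same definition works over $E^{\rm ur}$. It is compatible with base change to $E^{\rm ur}$ and is Galois-invariant.

**Lemma 3.1.** *Let $a$ be an auxiliary operator that acts on the geometric cohomology of $X_K$ as a projector onto a tempered summand $M$. Let $w\nmid p$, and let $z$ be a codimension-$n$ cycle over a finite extension $E$ of $F_w$. Then $z.T(a^3)$ is null.*

*Proof.* The module $M$ is pure of weight $-1$ [DZ, §11.1]. So $H^0(E,M)=0$, then $H^2(E,M)=0$ by duality, and $H^1(E,M)=0$ by the Euler characteristic formula. Hence $a$ kills the three graded pieces of the Hochschild–Serre filtration on $H^{2n}(X_{K,E},L(n))$. ∎

The isolating operators in (D6) are such projectors. From now on each $f_i$ contains the cube of one.

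**Proposition 3.2.** *Let $v\nmid p$ be split, with $K_v$ and $f_{i,v}$ arbitrary. Then $\lim_N\mathscr J_{v,N}=0$.*

*Proof.* Let $w\mid v$ and $E=F_w$. The $O$-module $H^{2n}(X_{K,E^{\rm ur}},O(n))$ is finitely generated, so some $p^b$ kills its torsion. If $z$ is an integral null cycle, then $p^bz$ has an integral primitive. Thus linking numbers of integral null cycles over $E^{\rm ur}$ lie in $p^{-b}O$.

The extension $F_r/F$ is unramified at $w$. Let $d_r$ be the order of $\mathrm{Frob}_w$ in $\Gamma_r$. I claim that $d_r\to0$ $p$-adically.

Write $w^h=(x)$ and put $\beta=x^{\rm c}/x$. Since $w\ne w^{\rm c}$, the element $\beta$ is not a root of unity. So $\beta$ has infinite order in $\mathrm U(1)(O_{F_0,\mathfrak p})\cong O_{F_0,\mathfrak p}^\times$, a group with an open pro-$p$ subgroup. This group maps to $\varprojlim\Gamma_r$ with finite kernel, consisting of global roots of unity, and $\beta$ maps to $\mathrm{Frob}_w^{\pm h}$. The claim follows.

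By (D5) and Lemma 3.1, over $E^{\rm ur}$ we have
$$\langle z_{1,N},z_{2,N}\rangle=\sum_{\sigma\in\Gamma_r}\langle z_{1,N},\ \sigma C_r.T(f_2)\rangle .$$
The summands have bounded denominators. They are constant on cosets of $\langle\mathrm{Frob}_w\rangle$, because $z_{1,N}$ is defined over $E$. So the sum lies in $d_rp^{-b'}O$, with $b'$ independent of $N$. ∎

## 4. Nonsplit places: geometry

Fix a nonsplit place $v\mid\ell$ at which $\mathrm G$ is quasi-split. Let $E=F\otimes_{F_0} F_{0,v}$, with residue cardinality $q$ and completed algebraic closure $C$.

In §§4–5, $G$ and $H$ denote the groups of $F_{0,v}$-points. Let $B=TN$ and $B^-=TN^-$ be opposite Borel subgroups, and let $\delta_B$ be the modulus character. Write $[g]$ for the Dirac measure at $g$.

The group $H$ has an open orbit with trivial stabilizer on $B\backslash G$. Choose $\gamma,\gamma'\in G$ with $B\gamma H$ and $B^-\gamma'H$ open.

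### 4.1 The flag variety

Fix a level $K^v$ whose prime-to-$\ell$ part is neat. Let $X_\infty=\varprojlim_{K_v}X^\diamondsuit_{K^vK_v,E}$. We let $G$ act on the left, by inverting Hecke translations.

The Hodge–Tate period map $\pi_{\rm HT}:X_\infty\to \mathrm{Fl}$ is $G$-equivariant, invariant under Hecke translations away from $v$, and functorial in the Shimura datum. Over $E$ the group becomes $\mathrm{GL}(A)\times\mathrm{GL}(A')$ with $A'=A\oplus E$, and
$$\mathrm{Fl}=\mathbf P(A)\times\mathbf P(A').$$
The pair $(A,A')$ is $(V_{n,v},V_{n+1,v})$ or its dual, depending on conventions. By functoriality, the diagonal cycle maps into the diagonal copy $\mathrm{Fl}_H$ of $\mathbf P(A)$.

Open and compact subsets of $\mathrm{Fl}$ are taken in its Berkovich space. This is a compact Hausdorff space on which $G$ acts continuously.

Choose bases $(e_i)$ and $(e'_j)$ in which $T$ is diagonal and $B$ is upper triangular. The Schubert cell $c_{ij}$ consists of the pairs $(x,y)$ whose last nonzero coordinates are $x_i$ and $y_j$. Put
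$$\Omega=\bigcup_{i+j\ge n+2}c_{ij},\qquad \Sigma=\mathrm{Fl}-\Omega=\bigcup_{i+j=n+1}\mathbf P\langle e_1,\dots,e_i\rangle\times\mathbf P\langle e'_1,\dots,e'_j\rangle .$$
Let $\Sigma^-$ be the analogue of $\Sigma$ for $B^-$:
$$\Sigma^-=\bigcup_{i+j=n+2}\mathbf P\langle e_i,\dots,e_n\rangle\times\mathbf P\langle e'_j,\dots,e'_{n+1}\rangle\ \subset\ \Omega .$$
Call $t\in T$ *contracting* if $|\alpha(t)|<1$ for every root $\alpha$ of $N$.

**Lemma 4.1.**

(a) *$\gamma\mathrm{Fl}_H\subset\Omega$ and $\gamma'\mathrm{Fl}_H\cap\Sigma^-=\emptyset$.*

(b) *Let $t$ be contracting and $S\subset\Omega$ compact. Every neighbourhood of $\Sigma^-$ contains $t^mS$ for all large $m$.*

(c) *If $g\in G$ and $g\mathrm{Fl}_H\cap\mathrm{Fl}_H=\emptyset$, then $g$ is regular semisimple for the action of $H\times H$.*

*Proof.* (a) General subspaces of $A'$ of complementary dimensions meet trivially. So the condition $g\mathrm{Fl}_H\cap\Sigma=\emptyset$ defines a nonempty Zariski open set. This set is $B\times H$-stable, so it contains $\gamma$. The argument for $\gamma'$ is the same.

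(b) The set $\Omega$ is covered by the open sets where $(x_a)_{a\ge i}\ne0$ and $(y_b)_{b\ge j}\neq0$, for $i+j=n+2$. On a compact subset of such a set, the ratio $\max_{a<i}|x_a|/\max_{a\ge i}|x_a|$ is bounded, and so is its analogue for $y$. Applying $t$ multiplies both ratios by at most a constant less than $1$. Their common zero locus lies in $\Sigma^-$.

(c) Put $x=g_n^{-1}g_{n+1}$. The hypothesis says that $x$ has no eigenvector in $A\otimes \bar E$.

Suppose $E[x]u\ne V_{n+1,v}$. Then the orthogonal complement of $E[x]u$ (or its annihilator, in the dual convention) is a nonzero $x$-stable subspace of $A$, a contradiction. So $u$ is cyclic for $x$. The Gram matrix of $u,xu,\dots,x^nu$ is therefore invertible, which is the criterion for regular semisimplicity. ∎

### 4.2 A congruence relation

Let $\Lambda=O/p^k$. For $W\subset\mathrm{Fl}$ open, let $j$ be the inclusion of $\pi_{\rm HT}^{-1}(W)$ in $X_\infty$, and put
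$$\mathsf H(W,\Lambda)=H^{2n}(X_\infty,j_!\Lambda(n)).$$
This is absolute cohomology over $E$. It is covariant in $W$ and commutes with filtered unions. An element $g\in G$ maps it to $\mathsf H(gW,\Lambda)$.

If $W$ is stable under a compact open pro-$\ell$ group $K_v$, then $\mathsf H(W,\Lambda)$ is the colimit of the corresponding groups at finite level [Sch, Proposition 14.9]. It is thus a smooth $K_v$-module, and its invariants are the corresponding group for $X_K$.

Every open set is a filtered union of relatively compact open subsets, each stable under some compact open subgroup. In particular $\mathsf H(\Omega,\Lambda)$ is a smooth $B$-module.

**Proposition 4.2.** *There is an element $Q\in\mathbf Z[1/\ell][T]$, independent of $k$, that kills the coinvariants $\mathsf H(\Omega,\Lambda)_N$. It is a product of factors $1-q^ms$, where $m\in\mathbf Z$, $s\in T$, and $\delta_B(s)$ is an odd power of $q$.*

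The proof is a minuscule case of the familiar computation that commutes constant terms with Hecke operators; see [HHS] for the setting. I use the functors $f_!$ for stacky maps, with composition, base change and the projection formula [GHW].

*Proof.* Write $\mathbf G,\mathbf B,\mathbf T$ for the restrictions of scalars from $F_{0,v}$ to $\mathbf Q_\ell$. Stacks of bundles on the Fargues–Fontaine curve are taken over $\bar{\mathbf F}_\ell$.

*Step 1: descent to $\mathrm{Bun}_{\mathbf G}$.* Our Shimura datum is of abelian type. By [DvHKZ, Theorem I] it has an Igusa stack in the sense of [Kim]. This gives a Hecke-equivariant isomorphism
$$X_\infty\cong\mathrm{Igs}\times_{\mathrm{Bun}_{\mathbf G}}\mathrm{Fl}^\diamondsuit,$$
under which absolute Frobenius acts through the second factor. The Hodge cocharacter is trivial at the other places above $\ell$, so the level at those places can be imposed on $\mathrm{Igs}$.

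Divide by Frobenius and work over $\mathrm{Div}=\operatorname{Spd}\breve E/\varphi^{\mathbf Z}$, over which $\operatorname{Spd}C$ is a $W_E$-torsor. Put $\mathcal A=R\pi_{{\rm HT}*}\Lambda$. By base change for qcqs maps [Sch, Proposition 17.6], $\mathcal A$ is $G$-equivariantly the pullback of a complex $\mathcal F$ on $\mathrm{Bun}_{\mathbf G}$.

*Step 2: one cell.* Let $c$ be a Schubert cell, viewed over $\mathrm{Div}$. Its $\mathbf T$-fixed point corresponds to a minuscule cocharacter $\lambda$ of $\mathbf T_E$. Points of $c$ are modifications of the trivial $\mathbf B$-bundle of relative position $\lambda$. We obtain a commutative square
$$\begin{array}{ccc}[c/B]&\xrightarrow{\ a\ }&\mathrm{Div}\times\mathrm{Bun}_{\mathbf B}^\lambda\\ {\scriptstyle b}\downarrow&&\downarrow{\scriptstyle 1\times\mathfrak q}\\ \mathrm{Div}\times[*/T]&\xrightarrow{\ \theta\ }&\mathrm{Div}\times\mathrm{Bun}_{\mathbf T}^\lambda .\end{array}$$
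Here $\mathrm{Bun}^\lambda_{\mathbf T}\cong[*/T]$ is a connected component of $\mathrm{Bun}_{\mathbf T}$, and $\mathrm{Bun}^\lambda_{\mathbf B}$ is its preimage.

The map $\theta$ modifies a $\mathbf T$-bundle by $\lambda$, and is an isomorphism. By Lubin–Tate theory [FS, §II.2], it acts on $W_E\times T$ by $(\sigma,s)\mapsto(\sigma,s\,r(\sigma))$, where
$$r(\sigma)=\mathrm N_{E/\mathbf Q_\ell}\big(\lambda(\mathrm{Art}_E^{-1}\sigma)\big)^{\pm1}.$$
The sign will not matter.

Next consider $a$. Take a bundle in $\mathrm{Bun}^\lambda_{\mathbf B}$ and any modification of it of relative position $\lambda^{-1}$. The modified bundle has locally trivial $\mathbf T$-bundle. It is therefore itself locally trivial, since $H^1(\mathcal O)$ vanishes pro-étale locally.

So $a$ is the fibre bundle associated with a $\mathbf B$-torsor and the Schubert cell through $\lambda^{-1}$. That cell is an affine space $\mathbf A^e$. As $\mathbf B$ is connected, $a_!\Lambda=\Lambda(-e)[-2e]$.

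Let $\mathfrak p:\mathrm{Bun}_{\mathbf B}\to\mathrm{Bun}_{\mathbf G}$ be the natural map. Then $\mathcal A|_c=a^*(\Lambda\boxtimes\mathfrak p^*\mathcal F)$, and the projection formula gives
$$\theta_!\,b_!(\mathcal A|_c)=\Lambda(-e)[-2e]\boxtimes\mathfrak q_!\mathfrak p^*\mathcal F .$$
On the right, $W_E$ acts only through the Tate twist. The cohomology groups of $b_!(\mathcal A|_c)$ are the modules $H^i_c(c_C,\mathcal A)_N$, twisted by an integral power of $\delta_B$ that comes from Haar measures on $N$.

Fix a geometric Frobenius $\sigma$, and put $s_c=r(\sigma)$. Then
$$\delta_B(s_c)=q^{\pm\langle2\rho,\lambda\rangle},\qquad \langle2\rho,\lambda\rangle\equiv\dim\mathrm{Fl}=2n-1\pmod 2 .$$
It follows that $\sigma$ acts on $H^i_c(c_C,\mathcal A(n))_N$ as $q^{m_c}s_c$, for an integer $m_c$ independent of $i$ and $k$.

*Step 3: assembling the cells.* Put $P(Y)=\prod_{c\subset\Omega}(Y-q^{m_c}s_c)$. Taking $N$-coinvariants is exact, because $\ell\ne p$. By excision, $P(\sigma)$ kills $M^i=H^i_c(\Omega_C,\mathcal A(n))_N$.

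Let $I$ be the inertia group. Then $P(\sigma)$ kills $H^0(I,M^i)$, and $P(q^{-1}\sigma)$ kills $H^1(I,M^i)=M^i_I(-1)$. Hence $P(1)P(q^{-1})$ kills every $H^a(E,M^i)$.

Galois cohomology commutes with $N$-coinvariants, since these are a filtered colimit of direct summands. The Hochschild–Serre filtration has three steps, so $Q=(P(1)P(q^{-1}))^3$ works. ∎

### 4.3 Vanishing of linking numbers

Choose a compact open pro-$\ell$ subgroup with Iwahori factorization $K_v=N_0T_0N_0^-$. By Lemma 4.1(a), we can take it so small that
$$K_v\gamma\mathrm{Fl}_H\subset\Omega,\qquad K_v\Sigma^-\subset\Omega-K_v\gamma'\mathrm{Fl}_H .$$
These conditions do not involve $K^v$.

Let $T^+$ be the monoid of $s\in T$ with $sN_0s^{-1}\subset N_0$ and $s^{-1}N_0^-s\subset N_0^-$. The map $s\mapsto U_s=e_{K_v}[s]e_{K_v}$ is multiplicative on $T^+$. Moreover $K_vsK_v=N_0sK_v$, and $U_s$ acts on $K_v$-invariants as $e_{N_0}[s]$. For $P\in O[T^+]$, write $P(U)$ for the corresponding operator.

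For a left-$K$-invariant Hecke measure $\varphi$, put $Z(\varphi)=Z.T(\varphi^\vee)$. This is a cycle on $X_K$. If $\varphi=\varphi^v\varphi_v$, its support lies over $\operatorname{supp}(\varphi_v)\mathrm{Fl}_H$.

**Proposition 4.3.** *There are a contracting $t\in T^+$ and a monic $R\in O[Y]$, none of whose roots is a unit, with the following property. Let $P\in O[T^+]$ be divisible by $Q$ in $O[T]$. For all large $m$, the measures*
$$\varphi_1=R(U_t)\,U_t^m\,P(U)\,[\gamma],\qquad \varphi_2=e_{K_v}[\gamma']$$
*satisfy:*

(a) *$\varphi_1^\vee\star\varphi_2$ has regular semisimple support;*

(b) *$\langle Z(\varphi_1^v\varphi_1),Z(\varphi^v_2\varphi_2)\rangle=0$ for all left-$K^v$-invariant $\varphi^v_1,\varphi^v_2$ for which both cycles are null.*

*Proof.* *Choice of $t$ and $R$.* Choose a $K_v$-stable open set $W\supset\Sigma^-$ with $\overline W\subset\Omega-K_v\gamma'\mathrm{Fl}_H$. By Lemma 4.1(b), there is a contracting $t\in T^+$ with $t\overline W\subset W$. Then $U_t$ acts on
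$$\mathbf H=\varprojlim_k\mathsf H(W,O/p^k)^{K_v}.$$
It factors through the analogous group for $W_1=K_vtW$, and $\overline{W_1}\subset W$.

By compactness there is a quasi-compact open $D\subset X_K^{\rm ad}$ that contains the complement of the preimage of $W$ and misses the preimage of $W_1$. So $U_t$ factors through the relative cohomology $\varprojlim_kH^{2n}(X_K^{\rm ad},D;O/p^k(n))$.

This module is finitely generated over $O$. Indeed, quasi-compact smooth rigid spaces have finite geometric cohomology modulo $p$ [Hub, Proposition 6.1.1], and finite $G_E$-modules have finite cohomology.

Therefore a monic polynomial in $U_t$ kills $\mathbf H$. Factor it as $RR'$, where the roots of $R$ are non-units and those of $R'$ are units. On $R(U_t)\mathbf H$, the operator $U_t$ has an inverse that is a polynomial in $U_t$ over $O$.

*Proof of (a).* The set $\operatorname{supp}(P(U)[\gamma])\mathrm{Fl}_H$ lies in a finite union of sets $N_0sK_v\gamma\mathrm{Fl}_H$. These are compact subsets of $\Omega$. By Lemma 4.1(b), there is an $m_0$ such that
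$$\operatorname{supp}\big(U_t^mP(U)[\gamma]\big)\,\mathrm{Fl}_H\subset W\qquad(m\ge m_0).$$
Fix $m\ge m_0$. Then $\operatorname{supp}(\varphi_1)\mathrm{Fl}_H\subset W$, while $\operatorname{supp}(\varphi_2)\mathrm{Fl}_H$ misses $W$. Lemma 4.1(c) gives (a).

*Proof of (b).* After scaling, we may assume that $z=Z(\varphi_1^v\,e_{K_v}[\gamma])$ is integral. Put $z'=P(U)z$, and let $y\in\mathbf H$ be the class of $U_t^mz'$.

Fix $k$, and let $\Lambda=O/p^k$. In $\mathsf H(\Omega,\Lambda)_N$, the class of $z'$ is $P$ times the class of $z$. It vanishes by Proposition 4.2. Hence $e_{N_1}\mathrm{cl}(z')=0$ for some compact open subgroup $N_1\subset N$. This equality already holds in $\mathsf H(W',\Lambda)$, for some $N_1$-stable open $W'$ with compact closure in $\Omega$.

For large $m'$ we have $t^{m'}N_1t^{-m'}\subset N_0$ and $t^{m'}W'\subset W$. Then, in $\mathsf H(W,\Lambda)$,
$$\mathrm{cl}(U_t^{m'}z')=e_{N_0}[t^{m'}]\,e_{N_1}\mathrm{cl}(z')=0 .$$
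So a power of $U_t$ kills the image of $R(U_t)y$ in $\mathsf H(W,\Lambda)$. Applying the polynomial inverse of $U_t$, we find that this image is zero. Thus $z_1=Z(\varphi^v_1\varphi_1)$ has zero class in $H^{2n}(X_K^{\rm ad},j_!\Lambda(n))$, for every $k$.

Put $z_2=Z(\varphi_2^v\varphi_2)$. Scale it so that it is integral and has zero class in $H^{2n}(X_{K,E},O(n))$. The integral class of $z_1$ vanishes too, so $z_1$ has an integral primitive. Modulo $p^k$, the linking number can be computed with any primitive, because two primitives differ by a global class and such a class pairs trivially with $z_2$.

By the vanishing just proved, there is a primitive modulo $p^k$ that comes from $H^{2n-1}((X_K-|z_1|)^{\rm ad},j_!\Lambda(n))$. Here we use the comparison of algebraic and analytic cohomology [Hub, §3.8]. This primitive restricts to zero on $|z_2|$, which lies outside the preimage of $W$. Hence $\langle z_1,z_2\rangle\equiv0\pmod{p^k}$ for every $k$. ∎

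## 5. Nonsplit places: test functions

We now show that the measures of Proposition 4.3 can detect a principal representation. Fix an isomorphism $\bar{\mathbf Q}_p\cong\mathbf C$, and write $I(\chi)$ for normalized induction from $B$.

Let $\vartheta$ be irreducible and tempered. I use three known facts.

- $\dim\operatorname{Hom}_H(\vartheta,\mathbf C)\le1$ [AGRS].
- The form $\alpha_\vartheta(\phi,\phi')=\int_H\langle h\phi,\phi'\rangle\,dh$ converges absolutely [Har].
- $\alpha_\vartheta\neq0$ exactly when $\vartheta$ is distinguished [BP].

**Lemma 5.1.** *For unitary $\chi$, the space $\operatorname{Hom}_H(I(\chi),\mathbf C)$ is spanned by $l_\chi(\phi)=\int_H\phi(\gamma h)\,dh$.*

*Proof.* The open orbit has full measure. So we may normalize the pairing of $I(\chi)$ with $I(\chi^{-1})$ as $\int_H\phi(\gamma h)\phi'(\gamma h)\,dh$. Then
$$\int_H\langle h\phi,\phi'\rangle\,dh=l_\chi(\phi)\,l_{\chi^{-1}}(\phi').$$
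Convergence and the use of Fubini's theorem follow from the same identity for $|\phi|,|\phi'|\in I(1)$.

This form has rank one. The representation $I(\chi)$ is a direct sum of tempered irreducibles, and the form is the direct sum of their forms $\alpha$. So exactly one summand is distinguished, and multiplicity one finishes the proof. ∎

**Lemma 5.2.** *Let $\vartheta$ be a distinguished constituent of $I(\chi)$, with $\chi$ unitary, and let $K_v$ be sufficiently small. Let $t\in T^+$ be contracting, and let $P_0\in\mathbf C[T^+]$ act invertibly on $\vartheta_N$. Then there is $s\in T^+$ such that, for infinitely many $m$,*
$$J_\vartheta\big([\gamma'^{-1}]\,U_t^m\,U_s\,P_0(U)\,[\gamma]\big)\ne0 .$$

*Proof.* Let $\xi$ and $\xi'$ be nonzero $H$-invariant generalized vectors of $\vartheta$ and $\vartheta^\vee$. Up to a nonzero constant, $J_\vartheta(f)=\langle f\xi,\xi'\rangle$. Put $x=e_{K_v}\gamma\xi$ and $x'=e_{K_v}\gamma'\xi'$. The quantity in the statement is a nonzero multiple of $\langle U_t^mU_sP_0(U)x,x'\rangle$.

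I claim that the image of $x$ generates $\vartheta_N$ over $\mathbf C[T]$. If not, a nonzero $T$-eigenfunctional on $\vartheta_N$ kills it. By Frobenius reciprocity, this functional is evaluation at $1$ for an embedding $\vartheta\subset I(\chi')$, where $\chi'$ is Weyl-conjugate to $\chi$.

By Lemma 5.1, this embedding sends $\xi$ to a nonzero multiple of the function $\Psi(b\gamma h)=\chi'\delta_B^{1/2}(b)$. For small $K_v$ we have $\Psi=1$ on $K_v\gamma$, for each of the finitely many $\chi'$. Hence $x(1)\ne0$, a contradiction. The same argument shows that $x'$ has nonzero image in $\vartheta^\vee_{N^-}$.

For small $K_v$, the map $\vartheta^{K_v}\to\vartheta_N$ is surjective and intertwines $U_s$ with $s$. It identifies $\vartheta_N$ with the summand $\vartheta^{\rm fs}$ on which $U_t$ is invertible, and $U_t$ is nilpotent on its kernel [Cas, §4].

Suppose the lemma fails, and let $x^{\rm fs}$ be the component of $x$ in $\vartheta^{\rm fs}$. On $\vartheta^{\rm fs}$, the identity is a linear combination of arbitrarily high powers of $U_t$. So $x'$ is orthogonal to every $U_sP_0(U)x^{\rm fs}$. These vectors span $\vartheta^{\rm fs}$.

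Thus a power of the transpose of $U_t$ kills $x'$. That transpose is the analogous operator for $B^-$ and $t^{-1}$. Hence $x'$ maps to zero in $\vartheta^\vee_{N^-}$, a contradiction. ∎

**Proposition 5.3.** *Suppose $\pi_v$ is principal, and let $K_v$ be small enough, in a sense depending only on local data. For every $K^v$ there are right-$K_v$-invariant measures $f_{1,v},f_{2,v}$ with these properties.*

1. *$f_v=f_{1,v}\star f_{2,v}^\vee$ has regular semisimple support.*
2. *$J_{\pi_v}(f_v)\ne0$.*
3. *$\mathscr J_{v,N}=0$ for all $N$, for every choice of the other components at level $K^v$ that makes both cycles null.*

*Proof.* Take $t,R$ from Proposition 4.3. Multiply $Q$ by a power of $t$ so that it lies in $O[T^+]$. Let $\vartheta=\pi_v^\vee$. The eigencharacters of $T$ on $\vartheta_N$ have the form $\chi'\delta_B^{1/2}$, with $\chi'$ unitary.

For each factor $1-q^ms$ in Proposition 4.2, the complex absolute value of $q^m\chi'\delta_B^{1/2}(s)$ is an odd power of $q^{1/2}$. So $Q$ is invertible on $\vartheta_N$.

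The values of $\chi'\delta_B^{1/2}$ are also $p$-adic units. Indeed, up to half-integral Tate twists, the components of $\chi'$ on the factors $E^\times$ of $T$ occur in the restrictions to $W_E$ of the $p$-adic Galois representations attached to $\Pi_n,\Pi_{n+1}$ or their duals [Car]. The remaining factor of $T$ is compact. So $R(t)$ is invertible on $\vartheta_N$.

Apply Lemma 5.2 with $P_0=R(t)Q$ to obtain $s$. Apply Proposition 4.3 with $P=sQ$, choosing $m$ large and as in Lemma 5.2. Put $f_{i,v}=\varphi_i^\vee$.

Properties 1 and 3 follow from Proposition 4.3. Property 2 follows from $J_{\pi_v}(f_v)=J_\vartheta(f_v^\vee)=J_\vartheta(\varphi_2^\vee\star\varphi_1)$. ∎

The analytic side is simpler.

**Lemma 5.4.** *Let $v\nmid p$ be any finite place, and let $f_v$ have regular semisimple support. Then $f_v$ is purely matched by a measure $f'_v$ supported on regular semisimple orbits that match $V_v$. If $v$ is nonsplit, this choice gives $\mathscr D_{v,N}=0$.*

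*Proof.* Under the matching of orbits, the orbital integrals of $f_v$ form a locally constant, compactly supported function. It is defined on the open and closed set of regular semisimple orbits that match $V_v$.

Over this set, the quotient map on the general linear side is a torsor with local sections. A partition of unity therefore realizes the function as the orbital integrals of an $f'_v$ supported above the set. We enlarge $L$ to contain the values of the transfer factor.

This $f_v'$ vanishes identically on every orbit that matches $V(v)_v$. All its twisted orbital integrals there are zero, and so are their derivatives. ∎

## 6. Proof of Theorem C

Write $X$ for the generic fibre of $\mathcal X$. Being crystalline can be checked after an unramified extension, so we make such extensions freely. The first step is a relative version of Kleiman's smoothing of cycles [Kle].

**Lemma 6.1.** *Let $\mathcal Y\subset\mathcal X$ be closed and flat of relative dimension $n-1$, with generic fibre $Y$. Let $z$ be a codimension-$n$ cycle whose closure misses $\mathcal Y$. After a finite unramified extension, $z$ has the same class in $H^{2n}(X,Y;L(n))$ as a cycle whose support has closure smooth over $O_E$ and disjoint from $\mathcal Y$.*

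*Proof.* Let $\mathcal D=\mathcal X\sqcup_{\mathcal Y}\mathcal X$, with generic fibre $D$. It is finite over $\mathcal X$, hence projective. Fix a very ample $\mathcal O(1)$.

Taking the difference between the two sheets gives a map $H^{2n}(D,L(n))\to H^{2n}(X,Y;L(n))$. It sends the class of a cycle $(z',z'')$ that avoids $Y$ to the class of $z'-z''$.

Let $\mathcal Z$ be the closure of a component of $z$, placed on the first sheet. It lies in the regular locus, so $\mathcal O_{\mathcal Z}$ is a perfect complex. In $K_0(\mathcal D)$ we can write
$$[\mathcal O_{\mathcal Z}]=[\mathcal V]-[\mathcal O(-a)^{\oplus b}]$$
with $\mathcal V$ a vector bundle.

By purity, the Chern classes of $\mathcal O_{\mathcal Z}(m)$ on $D$ vanish in degrees $0<i<n$. Its $n$-th Chern class is $(-1)^{n-1}(n-1)!$ times the cycle class. Therefore
$$(-1)^{n-1}(n-1)!\,\mathrm{cl}(\mathcal Z_E)=c_n(\mathcal V(m))-c_n\big(\mathcal O(m-a)^{\oplus b}\big).$$
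For large $m$, each of the two bundles is a globally generated bundle twisted by $\mathcal O(1)$. Its sections thus generate first-order jets and separate pairs of points. We may assume that its rank $\varrho$ is at least $n$.

For each such bundle, take $\varrho-n+1$ sections and consider the locus where they are dependent. The special fibre has dimension $2n-1$. For general sections over $\bar{\mathbf F}_p$, the following hold.

- The locus misses any given closed set of dimension at most $n-1$, because dependence at a point has codimension $n$. Apply this to $\mathcal Y$ and to both copies of the loci already chosen.
- It never contains both points above a point of $\mathcal X$, because this has codimension $2n$.
- The corank is never $2$ or more, because this has codimension $2n+2$.
- The sections are transverse to the corank-one stratum, because failure has codimension $2n$ in the space of jets at a point.

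Lift such sections to a finite unramified extension. By transversality and properness, the degeneracy loci are smooth over $O_E$. They embed disjointly in $\mathcal X-\mathcal Y$, and their cycle classes are the classes $c_n$ above. Applying the difference map proves the lemma. ∎

*Proof of Theorem C.* Let $Y=|z_2|$. The class of $z_1$ in $H^{2n}(X,Y;L(n))$ determines, by Hochschild–Serre, a class in
$$H^1\big(E,H^{2n-1}(X_{\bar E},Y_{\bar E};L(n))\big).$$
This is the extension class cut out by $z_1$ in $H^{2n-1}((X-|z_1|)_{\bar E},Y_{\bar E};L(n))$; see [Jan, §9]. The biextension is its pushout along the trace map of $z_2$. So the biextension depends on $z_1$ only through its class in $H^{2n}(X,Y;L(n))$.

By Lemma 6.1, we may therefore assume that the closure $\mathcal Z_1$ of $|z_1|$ is smooth. Exchanging $z_1$ and $z_2$ replaces the biextension by its Tate dual. A second application of the lemma makes the closure $\mathcal Z_2$ of $|z_2|$ smooth as well, and still disjoint from $\mathcal Z_1$.

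Put $U=X-Z_1$, where $Z_i=\mathcal Z_{i,E}$. It suffices to show that $H^{2n-1}(U_{\bar E},Z_{2,\bar E};L)$ is crystalline.

Let $M$ be the blow-up of $U\times\mathbf A^1$ along $Z_2\times0$, with the strict transform of $U\times0$ removed. It is the union of $U\times\mathbf G_m$ and a smooth divisor, the normal bundle of $Z_2$. Let $g:M\to U$ be the projection and $j:U-Z_2\to U$ the inclusion.

In the Gysin triangle for this divisor, the residue map is the restriction $L_U(-1)\to L_{Z_2}(-1)$. Together with the section $U\times1$, this gives $Rg_*L=L\oplus j_!L(-1)[-1]$. Hence $H^{2n-1}(U_{\bar E},Z_{2,\bar E};L)(-1)$ is a direct summand of $H^{2n}(M_{\bar E},L)$.

Finally, $M$ is the generic fibre of the complement of a relative normal crossings divisor in the smooth projective $O_E$-scheme
$$\mathrm{Bl}_{\mathcal Z_2\times0}\big(\mathrm{Bl}_{\mathcal Z_1}\mathcal X\times\mathbf P^1\big).$$
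The rational $p$-adic cohomology of such a complement is crystalline for every $p$ [Fal]. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Let $\mathcal R$ be the set of nonsplit places above the primes that fail (B). It is finite, and $\pi_v$ is principal for $v\in\mathcal R$. Make the following choices in order.

1. Choose a split place $v_*$ whose residue characteristic differs from $p$ and from those in $\mathcal R$. By Ichino–Zhang [Zh, Appendix A], the relative character of a tempered distinguished representation is nonzero on the regular semisimple locus. Choose $f_{1,v_*}$ supported there with $J_{\pi_{v_*}}(f_{1,v_*})\ne0$.

2. At every other split place where $\pi$ ramifies, choose any $f_{1,v}$ with $J_{\pi_v}(f_{1,v})\neq0$. At these places and at $v_*$, choose $K_v$ so that $f_{1,v}$ is bi-invariant, and put $f_{2,v}=e_{K_v}$. Take $K_{v_*}$ small enough to make the level neat.

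3. At nonsplit places outside $\mathcal R$, use the data of (D2). At the remaining split places, use hyperspecial level and unit measures. For $v\in\mathcal R$, take $K_v$ as in Proposition 5.3. This fixes $K$.

4. For each $v\in\mathcal R$, take $f_{1,v},f_{2,v}$ from Proposition 5.3. These choices depend on $K$ but not on one another.

5. At $v_*$ and at the places in $\mathcal R$, choose $f'_v$ by Lemma 5.4. At the other split places choose any matching measures, equal to the unit measure almost everywhere.

6. Choose the Gaussian and insert the auxiliary operators required by (D2), (D6) and Lemma 3.1. This does not change $K$, so Proposition 5.3 still applies.

The resulting $f$ has nonzero relative character at $\pi$. Now compare the two expansions in (D1).

| Place $v$ | Result | Reason |
|---|---|---|
| split, $v\nmid p$ | $\mathscr J_{v,N}\to0$, and it is zero outside a fixed finite set | Proposition 3.2, (D3) |
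| $v\mid p$ | $\mathscr J_{v,N}\to0$ | (D4), Theorem C |
| $v\in\mathcal R$ | $\mathscr J_{v,N}=0=\mathscr D_{v,N}$ | Proposition 5.3, Lemma 5.4 |
| nonsplit, $v\notin\mathcal R$ | $\mathscr J_{v,N}=\mathscr D_{v,N}$ | (D2) |

Hence $\mathscr J(f)=\partial\mathscr I(f')$, and (D6) gives (1). ∎

*Proof of Corollary B.* Under condition 5, $\Pi$ is non-exceptional [DZ, §1.1]. Since $\alpha\neq0$, formula (1) shows that $\partial\mathscr L_p(\mathrm M_\Pi)\ne0$ implies $Z_\pi\ne0$. For admissible $p$, the condition $Z_\pi\neq0$ implies that the Selmer group has dimension one [LTXZZ, Theorem 1.1.9].

It remains to show that $\pi_v$ is principal when $v$ is nonsplit and $\Pi_v$ is unramified. For $\nu=n,n+1$, the parameter of $\Pi_{\nu,v}$ is a sum of unitary unramified characters, and it is conjugate-selfdual of sign $(-1)^{\nu-1}$.

The characters $\chi$ with $\chi^2\ne1$ occur in pairs $\chi,\chi^{-1}$. Of the two characters with $\chi^2=1$, any whose sign differs from $(-1)^{\nu-1}$ has even multiplicity.

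If $\nu$ is even, this applies to the trivial character, and the other character then has even multiplicity by parity. If $\nu$ is odd, exactly one of the two has odd multiplicity, and it has sign $+1$.

In both cases the parameter factors through the $L$-group of the maximal torus of a Borel subgroup. Such a parameter is relevant only for the quasi-split group, and its packet consists of the constituents of the corresponding unitary principal series [Mok, KMSW]. ∎
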